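\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{SYZ mirror symmetry for complete Calabi-Yau surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Strominger-Yau-Zaslow mirror symmetry for every complete, non-compact, non-flat Calabi-Yau surface with a special Lagrangian fibration. If the $B$-field avoids finitely many explicit hypersurfaces there is a unique mirror, and otherwise there is no smooth one. Passing to the mirror is an involution which inverts the volume of the fibers, exchanges the two affine structures on the base, and exchanges complex and K\"ahler periods. This extends a theorem of Collins-Jacob-Lin to all rational elliptic surfaces and all Kodaira fibers, and replaces their local mirror map for del Pezzo surfaces by a global isomorphism. In their setting we also treat the K\"ahler classes for which a fibration is topologically obstructed. We show that a special Lagrangian foliation always exists near infinity, with no Diophantine condition.
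\end{abstract}

\maketitle

\section{Introduction}

This paper establishes SYZ mirror symmetry, as a global statement, for complete non-compact Calabi-Yau surfaces. We have in mind the following form of the conjecture of \cite{SYZ}, which is the one studied in \cite{CJL2}.

\begin{conj}[Strominger-Yau-Zaslow]\label{conj}
A Calabi-Yau manifold near a large complex structure limit has a mirror Calabi-Yau manifold such that:
\begin{enumerate}
\item both manifolds are fibered by special Lagrangian tori;
\item the bases can be identified so that the complex affine structure of each is the symplectic affine structure of the other, and the fibers have reciprocal volumes;
\item a mirror map identifies, locally, the complex moduli of one with the complexified K\"ahler moduli of the other.
\end{enumerate}
\end{conj}

For K3 surfaces, dual fibrations come from hyperK\"ahler rotation, as in the work of Gross-Wilson \cite{GW1,GW2}. Collins-Jacob-Lin \cite[Theorem 1.6]{CJL2}, building on \cite{CJL1}, proved Conjecture~\ref{conj} for a pair of non-compact surfaces. One is the complement of a smooth anti-canonical curve in a del Pezzo surface of degree $k$, with the exact Tian-Yau metric \cite{TY}. The other is the complement $X_e$ of an $I_k$ fiber in a rational elliptic surface, with a metric of the kind constructed by Hein \cite{Hein}.

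Their results are restricted in three ways. First, only one rational elliptic surface in each deformation family occurs, the one with trivial periods, and only its K\"ahler moduli vary. Second, the mirror map is a local diffeomorphism whose image is not determined. Third, special Lagrangians are constructed only for K\"ahler classes which are rational near infinity, and these lie in countably many hyperplanes.

Much has since been learned about the surfaces themselves. Sun-Zhang \cite{SZ} classified the ends of hyperK\"ahler $4$-manifolds of finite energy, and Ozuch \cite{Oz} showed that finite $b_2$ implies finite energy. There are compactification and Torelli theorems \cite{CC,CV,CW,CJL3,HSVZ2}, and the period domains are known \cite{LL}. For the fibrations of \cite{CJL1}, affine structures and collapsing are studied in \cite{LLL,LT}. Homological mirror symmetry for these surfaces is treated in \cite{AKO,Va}. To our knowledge, however, \cite{CJL2} remains the strongest result on Conjecture~\ref{conj} for complete surfaces. Here we remove the first two restrictions, and we determine what replaces the fibration in the third.

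We first fix terminology. A \emph{Calabi-Yau surface} $(X,\omega,\Omega)$ is a connected non-compact complex surface $(X,J)$ with a complete K\"ahler form $\omega$ and a holomorphic $2$-form $\Omega$ such that $2\omega^2=\Omega\wedge\overline\Omega$. We assume nothing about its curvature or topology. Its hyperK\"ahler rotation is the complex structure $K$ with K\"ahler form and holomorphic $2$-form
\begin{equation}\label{eq:rot}
\kappa=\Re\Omega,\qquad \Theta=\Im\Omega+i\omega .
\end{equation}
Special Lagrangian surfaces are the same as $K$-holomorphic curves. Accordingly, a \emph{special Lagrangian fibration} is a proper $K$-holomorphic map $\pi:X\to\Sigma$ onto a Riemann surface, with connected fibers.

Let $H$ be $H_2(X,\Z)$ modulo torsion. We view cohomology classes as functions on $H$. Let $E\in H$ be the class of a fiber and $V=\Omega(E)>0$ its volume. Following Hitchin \cite{Hit}, a loop $\gamma$ in a smooth fiber defines two cotangent vectors to $\Sigma$,
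\[
a(\gamma)(v)=\int_\gamma\iota_v\omega,\qquad c(\gamma)(v)=\frac1V\int_\gamma\iota_v\Im\Omega .
\]
These give the symplectic and complex affine structures. Two fibrations are \emph{$T$-dual} if there are a homeomorphism $\phi:\Sigma\to\check\Sigma$, restricting to a diffeomorphism between the sets of regular values, and an isomorphism $j$ over $\phi$ of the local systems $H_1(F,\Z)$ of the smooth fibers, such that
\[
\phi^*\check a(j\gamma)=c(\gamma),\qquad \phi^*\check c(j\gamma)=a(\gamma).
\]
By Poincar\'e duality, $j$ makes corresponding fibers dual tori.

Let $Q\subset H$ be generated by the components of the fibers. A \emph{root} is a class $\delta\in Q$ with $\delta^2=-2$. Let $W$ be the group generated by the reflections $s_\delta(x)=x+(x\cdot\delta)\delta$ in the roots. If all fibers are irreducible, there are no roots and $W$ is trivial.

A \emph{$B$-field} is a homomorphism $B:H\to\R/\Z$ with $B(E)=0$. It is \emph{regular} if $B(\delta)\neq0$ for every root $\delta$. An \emph{SYZ surface} is a non-flat Calabi-Yau surface together with a special Lagrangian fibration and a $B$-field. Its complex and K\"ahler period points $p,q\in\Hom(H/\Z E,\C^*)$ are
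\[
p=\exp\big(2\pi i[\Omega]/V\big),\qquad q=\exp\big(2\pi i(B+i[\omega])\big).
\]

\begin{defn}\label{def:mirror}
Two SYZ surfaces $X,\check X$ are \emph{mirror} if there is a diffeomorphism $\Psi:X\to\check X$, taking fibers to fibers, with
\begin{equation}\label{eq:Psi}
\Psi^*\check\omega=\Im\Omega/V,\qquad \Psi^*\Im\check\Omega/\check V=\omega,
\end{equation}
and there is $w\in W$ such that $\mu=\Psi_*\circ w$ satisfies $\check p\circ\mu=q$ and $\check q\circ\mu=p$.
\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be an SYZ surface.
\begin{itemize}
\item[$(i)$] An SYZ surface $\check X$ is $T$-dual to $X$ if and only if there is a diffeomorphism $\Psi$ taking fibers to fibers and satisfying \eqref{eq:Psi}. In this case $V\check V=1$.
\item[$(ii)$] $X$ has a mirror if and only if its $B$-field is regular.
\item[$(iii)$] The mirror is unique up to isomorphism. Its $B$-field is regular, and its mirror is $X$.
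\end{itemize}
\end{thm}

We will see that $(X,K)$ is the complement of a fiber $D$ in a rational elliptic surface, and that every such complement occurs. So the theorem covers gravitational instantons of types $ALG$, $ALG^*$, $ALH$ and $ALH^*$. There are finitely many roots modulo $E$, so the regular $B$-fields form a dense open set. When the fibers are irreducible there is no condition at all.

The surfaces of \cite{CJL2} are of type $ALH^*$. For such a surface the radical $H_\infty\subset H$ of the intersection form has rank two. We call an $ALH^*$ surface \emph{elliptic} if $(X,J)$ is the complement of an $I_k$ fiber in a rational elliptic surface, along which $\Omega$ has a simple pole. We say it is of \emph{Tian-Yau type} if $\omega$ is asymptotic to the Calabi ansatz. By \cite{HSVZ2}, $(X,J)$ is then the complement of a smooth anti-canonical curve in a weak del Pezzo surface, and $\omega$ is a possibly non-exact Tian-Yau metric.

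Fix one of the ten deformation families of del Pezzo surfaces, of degree $k$. Let $\check{\mathcal M}_{cpx}$ be the moduli space of triples $(\check Y,\check D,\gamma)$, where $\check Y$ is in this family, $\check D$ is a smooth anti-canonical curve and $\gamma\in H_1(\check D,\Z)$ is primitive. Normalize the $2$-form $\check\Omega$ with a simple pole on $\check D$ to have period $1$ on the circle bundle over $\gamma$. Let $\check{\mathcal M}^\circ_{cpx}$ be the complement of the walls
\[
\Im\check\Omega(\delta)=0,\qquad \delta\in H_2(\check Y\setminus\check D,\Z),\quad\delta^2=-2 .
\]
On the corresponding surface $X_e$, fix a bad cycle $\mathsf C$ in the sense of \cite{Hein,CJL2}, and normalize its $2$-form by $\Omega_e(\mathsf C)=1$. Set
\[
\mathcal M_{\text{K\"ah}}=\big\{B+i[\omega]\ :\ [\omega]\text{ is K\"ahler on }X_e,\ \omega(\mathsf C)=0,\ B(\mathsf C)=0\big\}\big/\operatorname{Aut}(X_e,\Omega_e,\mathsf C).
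\]

\begin{thm}\label{thm:dP}
Among $ALH^*$ SYZ surfaces with regular $B$-field, the following hold.
\begin{itemize}
\item[$(i)$] The mirror involution is a bijection between the elliptic surfaces and those surfaces of Tian-Yau type whose $B$-field has finite order on $H_\infty$.
\item[$(ii)$] For exact Tian-Yau metrics with zero $B$-field it gives a bijection
\[
\check{\mathcal M}^\circ_{cpx}\longrightarrow\mathcal M_{\text{K\"ah}},
\]
which is the identity in the holomorphic local coordinates $\check p$ and $q$. On the walls the zero $B$-field is not regular, so there is no mirror.
\end{itemize}
\end{thm}

Part $(i)$ provides a mirror for every rational elliptic surface with an $I_k$ fiber, in every K\"ahler class which is rational near infinity.

Our last result concerns all K\"ahler classes. On any $ALH^*$ surface there is a non-zero class $E\in H_\infty\otimes\R$ with $\omega(E)=0$. On an elliptic surface it is unique up to scale, and $[\omega]$ is rational near infinity exactly when the line $\R E$ is rational.

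\begin{thm}\label{thm:fol}
Let $(X,\omega,\Omega)$ be a Calabi-Yau surface of type $ALH^*$. There is a compact set $Z\subset X$ with the following property. Let $0\ne E\in H_\infty\otimes\R$ satisfy $\omega(E)=0$, and choose the phase of $\Omega$ so that $\Omega(E)>0$.
\begin{itemize}
\item[$(i)$] An open set containing $X\setminus Z$ is foliated by complete special Lagrangian surfaces. The foliation is conjugate to the linear foliation of the model end in the direction $E$, by a map exponentially close to the identity.
\item[$(ii)$] If $\R E$ is rational, the leaves are smooth fibers of a special Lagrangian fibration of $X$. Otherwise each leaf is a cylinder which is dense in a compact hypersurface, and the foliation is defined by a closed $K$-holomorphic $1$-form.
\item[$(iii)$] If $[\Theta]$ is injective on $H$, as it is for a very general K\"ahler class, then the foliation does not extend to a $K$-holomorphic foliation of $X$, even with singularities.
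\end{itemize}
\end{thm}

The fibrations in the rational case are due to \cite{CJL1,CJL2,CJL3}. What is new in that case is that $Z$ does not depend on $E$. Thus a single compact set contains the singular fibers of all the infinitely many fibrations of a Tian-Yau surface.

In the irrational case one expects small divisors, as in Koike's theorem on neighborhoods of cycles of rational curves \cite{Ko}, which assumes a Diophantine condition. For smooth anti-canonical curves the corresponding condition was recently removed by Chen-Filip-Sun-Tosatti-Zhang \cite{CFSTZ}. Our proof uses no compactification. The special Lagrangian equation has divergence form along the leaves, and this cancels the small divisors.

\begin{rk}
For a general SYZ surface we prove point (3) of Conjecture~\ref{conj} as an exchange of period points. We identify these with moduli of algebraic surfaces only in the setting of Theorem~\ref{thm:dP}. We do not attach a mirror to the irrational foliations.
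\end{rk}

The paper is organized as follows. Section~\ref{sec:res} identifies the surface $(X,K)$ and describes its translations. Section~\ref{sec:fol} proves Theorem~\ref{thm:fol}. Section~\ref{sec:moduli} classifies the complete Calabi-Yau metrics on $(X,K,\Theta)$. Sections~\ref{sec:res} and~\ref{sec:moduli} are tools, and they overlap with the classification results quoted above; we give direct arguments which treat all Kodaira types together. Section~\ref{sec:MS} proves Theorems~\ref{thm:main} and~\ref{thm:dP}. As in \cite{GW1,CJL2}, the mirror is obtained by two hyperK\"ahler rotations. Between them we replace the K\"ahler class of $(X,K)$ by a class determined by the $B$-field.

\section{Rational elliptic surfaces and translation maps}\label{sec:res}

In this section and in Section~\ref{sec:moduli}, complex analytic notions refer to $K$.

\subsection{The elliptic fibration}

Let $\pi:X\to\Sigma$ be a special Lagrangian fibration of a Calabi-Yau surface. Since the canonical bundle is trivial, $\pi$ is a relatively minimal elliptic fibration without multiple fibers. By Yau's Liouville theorem, bounded holomorphic functions on the universal cover of $X$ are constant. Hence $\Sigma$ is $\C$ or $\C^*$. In the second case $X$ has two ends, so it splits off a line and is flat. From now on we assume $\Sigma=\C$, with coordinate $z$, and we put $t=\log|z|$.

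We use the standard estimates for non-negative Ricci curvature, which can be found in \cite{Li,SC}.

\begin{lem}\label{lem:grad}
The function $|dt|$ is bounded outside a compact set.
\end{lem}

\begin{proof}
We use the usual truncation argument for Green's functions. Let $u=\max(t,0)$. All fibers have area $V$, so integrating $du\wedge d^cu\wedge\kappa$ gives
\[
\int_{\{a<u<b\}}|du|^2\le C(b-a).
\]
Let $x$ be at a large distance $r$ from a fixed point $x_0$. Let $U=B(x_0,2r)$, let $m$ be a median of $u$ on $U$, and put $A=r^2/|U|$. For $a>0$, each of the functions $\min((u-m)_\pm,a)$ vanishes on half of $U$. The $L^4$ Sobolev-Poincar\'e inequality on $U$ therefore gives
\[
a^2\left(\frac{|U\cap\{|u-m|>a\}|}{|U|}\right)^{1/2}\le CAa .
\]
Integrating the distribution function, we see that the mean of $|u-m|$ over $U$ is at most $CA$.

The function $u$ is harmonic on $B(x,r/2)$, whose volume is comparable to $|U|$. The mean value inequality and the Cheng-Yau estimate give $|du|(x)\le CA/r=Cr/|U|$. This is bounded, because the volume growth is at least linear.
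\end{proof}

Write $\Theta=dz\wedge\vartheta$, where $\vartheta$ is a holomorphic $1$-form on each smooth fiber $F_z$. Let $\lambda(z)$ be the covolume of its period lattice. Let $y(z)=\Im\tau$, where $\tau$ is the modulus of $F_z$ in the standard fundamental domain. Since $|\Theta|$ is constant,
\begin{equation}\label{eq:fiber}
\kappa|_{F_z}=c_0\,|dz|^2\, i\vartheta\wedge\overline\vartheta
\end{equation}
for a universal constant $c_0$, where $|dz|$ is the norm in the Calabi-Yau metric.

\begin{prop}\label{prop:res}
For large $|z|$ the fiber $F_z$ is smooth, $\lambda\le C$ and $y\le Ct$. Moreover, one of the following holds.
\begin{itemize}
\item[$(i)$] $X=Y\setminus D$, where $Y$ is a rational elliptic surface with a section, $D$ is a fiber, and $\Theta$ is a rational $2$-form with divisor $-D$.
\item[$(ii)$] $X$ is the product of $\C$ and an elliptic curve, and $\Theta$ is translation invariant.
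\end{itemize}
\end{prop}

\begin{proof}
The form $\vartheta$ trivializes $\pi_*K_{X/\C}$. So the Weierstrass invariants $g_2,g_3$ of $(F_z,\vartheta)$ and the discriminant $\Delta=g_2^3-27g_3^2$ are entire functions of $z$. The behavior of the corresponding modular forms at the cusp gives
\[
|g_2|\lambda^2\le Cy^2,\qquad |g_3|\lambda^3\le Cy^3,\qquad C^{-1}y^6e^{-2\pi y}\le|\Delta|\lambda^6\le Cy^6e^{-2\pi y}.
\]
Integrating \eqref{eq:fiber} and using Lemma~\ref{lem:grad}, we get $\lambda\ge C^{-1}|z|^{-2}$ for large $|z|$. Hence $|\Delta|\le C|z|^{12}$, and $\Delta$ is a non-zero polynomial.

In particular $|\Delta|\geq C^{-1}$ for large $|z|$, which gives $\lambda\le C$ and $y\le Ct$. It follows that $g_2$ and $g_3$ are polynomials of degrees at most $4$ and $6$.

The surface $X$ is a torsor under its Jacobian fibration \cite[V.9, V.11]{BHPV}. It has a section, because $H^1(\C,R^1\pi_*\mathcal O)$ and $H^2(\C,R^1\pi_*\Z)$ vanish. So $X$ is the minimal resolution of the Weierstrass surface defined by $g_2,g_3$. If both are constant we are in case $(ii)$. Otherwise the degree bounds show that the equation extends to a minimal Weierstrass equation over $\mathbb P^1$ with fundamental line bundle $\mathcal O(1)$. This is case $(i)$.
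\end{proof}

\subsection{Translation maps}

Fix a section $o$ of $X\to\C$. Translation by any holomorphic section is an automorphism of $X$ preserving $z$ and $\Theta$. Let $v$ be the holomorphic vector field tangent to the fibers with $\vartheta(v)=1$. For a holomorphic function $h(z)$, let $T_h$ be the time one flow of $hv$. It is a translation homotopic to the identity.

The next lemma is due in substance to \cite{GW2,Hein,CJL2}.

\begin{lem}\label{lem:ddc}
Let $U\subset\C$ be a domain, and let $\kappa,\kappa'$ be cohomologous K\"ahler forms on $\pi^{-1}(U)$. Then $\kappa'=T_h^*\kappa+dd^c\varphi$ for some $h\in\mathcal O(U)$ and some smooth function $\varphi$.
\end{lem}

\begin{proof}
By the Leray spectral sequence and relative duality, $\beta\mapsto\int_{F_z}\vartheta\wedge\beta$ is an isomorphism $H^{0,1}(\pi^{-1}(U))\to\mathcal O(U)$. Write $\kappa'-\kappa=d(\beta+\overline\beta)$, where $\beta$ is a $\bar\partial$-closed $(0,1)$-form. Cartan's formula gives
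\[
T_h^*\kappa-\kappa=d(\beta_h+\overline{\beta_h}),\qquad\beta_h=\int_0^1T_{sh}^*(\iota_{hv}\kappa)\,ds ,
\]
and $\beta_h$ corresponds to the function $\kappa(E)h$. So we can choose $h$ to make $\beta-\beta_h$ $\bar\partial$-exact.
\end{proof}

Now let $X=Y\setminus D$. The class $E$ is primitive and lies in the radical of $H$, and $Q/\Z E$ is negative definite. The components of a reducible fiber are the simple roots of an affine root system, and $W$ is generated by the commuting affine Weyl groups of these fibers. Translations normalize $W$.

We call a real class \emph{positive} if it is positive on every component of every fiber. An affine Weyl group acts simply transitively on alcoves. Hence:
\begin{equation}\label{eq:alcove}
\begin{gathered}
\text{if $b(E)>0$ and $b$ vanishes on no root,}\\
\text{then $b\circ w$ is positive for exactly one $w\in W$.}
\end{gathered}
\end{equation}
Conversely, a positive class vanishes on no root.

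For $n\in\Hom(H,\Z)$ with $n(E)=0$, define $\tau_n(x)=x+n(x)E$. The following lemma will show that the mirror depends only on the $B$-field modulo integral classes.

\begin{lem}\label{lem:trans}
Every $\tau_n$ has the form $w\circ T_*$, where $w\in W$ and $T$ is a translation.
\end{lem}

\begin{proof}
Let $Q^\sharp\subset\Hom(H,\Z)$ consist of the maps $x\mapsto x\cdot\delta$ with $\delta\in Q$. These are the classes of vertical divisors. For a root $\delta$ we have $s_{E-\delta}s_\delta(x)=x+(x\cdot\delta)E$. Hence $\tau_m\in W$ for all $m\in Q^\sharp$.

Since $H^2(X,\mathcal O)=0$, every element of $\Hom(H,\Z)$ is the class of a holomorphic line bundle. A line bundle of class $n+[o]$ has degree one on the fibers. Its direct image has rank one, so it has a non-zero holomorphic section. The zero divisor is the sum of a section $\sigma$ of $\pi$ and a vertical divisor. Thus $n\equiv[\sigma]-[o]$ modulo $Q^\sharp$. In the same way, a line bundle which is trivial on all smooth fibers has class in $Q^\sharp$.

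Let $T$ be translation by $\sigma$. Abel's theorem on the smooth fibers now gives $M\circ T_*\equiv M-M(E)n$ modulo $Q^\sharp$, for every $M\in\Hom(H,\Z)$. So $g=\tau_n\circ T_*$ satisfies
\begin{equation}\label{eq:g}
M\circ g-M\in Q^\sharp\qquad\text{for all }M\in\Hom(H,\Z).
\end{equation}
Elements of $W$ also satisfy \eqref{eq:g}, and any map satisfying it fixes $Q^\perp$ pointwise.

By Kodaira's description of the group structure on singular fibers, $T$ permutes the components of each fiber by a diagram symmetry belonging to the extended affine Weyl group. Hence $g$ acts on $Q/\Z E$ in the same way as some $w\in W$. The subgroups $Q$ and $Q^\perp$ span $H$ over $\mathbb Q$, so $w^{-1}g$ is the identity on $H/\Z E$. It also fixes $E$, so it equals $\tau_m$ for some $m$. Taking $M=[o]$ in \eqref{eq:g} for $w^{-1}g$ gives $m\in Q^\sharp$. Therefore $g\in W$, and $\tau_n=g\circ T_*^{-1}$.
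\end{proof}

\section{Special Lagrangian foliations}\label{sec:fol}

\subsection{The model foliations}

Let $N$ be a compact quotient of the Heisenberg group, with an invariant coframe satisfying
\[
de^1=de^2=0,\qquad de^3=e^1\wedge e^2 .
\]
The dual frame satisfies $[e_2,e_1]=e_3$. The field $e_3$ is central, and it generates a circle action whose quotient is a $2$-torus. The $ALH^*$ model is $N\times(t_0,\infty)$ with the Gibbons-Hawking triple
\[
\omega_1=e^1\wedge e^3+t\,e^2\wedge dt,\qquad\omega_2=e^2\wedge e^3+t\,dt\wedge e^1,\qquad\omega_3=d(te^3).
\]
The form $\omega_3$ is the Calabi ansatz, and $\omega_1,\omega_2$ give a basis of $H^2(N,\R)$. We may change $(e^1,e^2)$ by an element of $O(2)$, multiplying $e^3$ by its determinant. This rotates the triple and multiplies $\omega_3$ by the determinant.

We use two known facts about an $ALH^*$ surface $X$.

\begin{thm}\label{thm:ALH}
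\begin{itemize}
\item[$(i)$] \cite[Theorem 6.19]{SZ} The end of $X$ can be identified with a model so that, after a constant rotation, the hyperK\"ahler triple of $X$ differs from $(\omega_1,\omega_2,\omega_3)$ by $O(e^{-\epsilon t})$, with all derivatives, for some $\epsilon>0$.
\item[$(ii)$] \cite[Section 3]{CJL3} For each primitive class in $H_2(N,\Z)$, one of the parallel complex structures makes $X$ the complement of an $I_k$ fiber in a rational elliptic surface, with the given class as fiber class.
\end{itemize}
\end{thm}

In $(i)$ we may measure norms in the product metric on $N\times\R$, after decreasing $\epsilon$. In $(ii)$, $H$ is an extension of $D^\perp\subset H_2(Y,\Z)$ by the group generated by a bad cycle, and the radical of $D^\perp$ is generated by the fiber. These two cycles generate $H_2(N,\Z)$, so $H_\infty=H_2(N,\Z)$.

Let $E$ be as in Theorem~\ref{thm:fol}. Choose the coframe so that $E$ is Poincar\'e dual in $N$ to a multiple of $e^2$. Then $\omega_2(E)=\omega_3(E)=0$ and $\omega_1(E)\ne0$. In particular $\Omega(E)\neq 0$, and our choice of phase gives $\Theta(E)=0$.

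We may multiply $\Theta$ by a unit complex number or replace it by its conjugate, since neither affects the claims of the theorem. After doing so, $\Theta$ is asymptotic to
\[
\Theta_0=\omega_2+i\omega_3=(e^2+i\,dt)\wedge\alpha,\qquad\alpha=e^3-it\,e^1 .
\]
Integrating from $t=\infty$, we write $\Theta=\Theta_0+d\eta$, where $\eta=O(e^{-\epsilon t})$ with all derivatives.

The \emph{linear foliation} in the direction $E$ is spanned by the commuting fields $e_1$ and $e_3$. Its leaves are the preimages in $N\times\{t\}$ of straight lines in the $2$-torus, and $\Theta_0$ vanishes on them. All constants below are uniform in the coframe, and so do not depend on $E$.

\subsection{The linear problem}

For $t\ge1$ consider the leafwise Cauchy-Riemann operator $L=e_1+ite_3$ on $N$. In an irrational direction it has no bounded inverse. We will only need to invert it on leafwise derivatives.

\begin{lem}\label{lem:linear}
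There are operators $A_1,A_3$ on complex functions on $N$, commuting with $e_1$ and $e_3$, such that
\[
LA_1=e_1,\qquad LA_3=e_3,\qquad e_3A_1=e_1A_3 .
\]
For each integer $s\ge0$, these operators and their $t$-derivatives are bounded on the Sobolev space $H^s(N)$, uniformly for $t\ge1$.
\end{lem}

\begin{proof}
Decompose $L^2(N)$ into the eigenspaces $e_3=i\ell$ of the circle action. Suppose $\ell\neq0$. Since $e_1$ is skew-adjoint, $L=e_1-t\ell$ is invertible, and we set $A_j=L^{-1}e_j$. Then $\|A_1\|\le1$ and $\|A_3\|\le1/t$ on $L^2$. The resolvent $L^{-1}$ preserves smoothness, because the flow of $e_1$ grows polynomially in every $C^m$ norm.

For $\ell=0$, set $A_3=0$ and let $A_1$ be the orthogonal projection onto $(\ker e_1)^\perp$. This is a Fourier multiplier on the $2$-torus. The stated identities hold on each eigenspace.

The operator $A_1+itA_3$ is a projection which commutes with $e_2$ and does not depend on $t$. Since $[e_2,L]=e_3$, we obtain
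\[
[e_2,A_3]=-A_3^2,\qquad[e_2,A_1]=itA_3^2,\qquad\partial_tA_j=-iA_3A_j .
\]
The bounds follow by induction on $s$ and on the number of $t$-derivatives.
\end{proof}

\subsection{Existence of the foliation}

\begin{prop}\label{prop:conj}
There are a number $t_1$, independent of $E$, and a $C^3$ diffeomorphism $\Phi$ of $N\times(t_1,\infty)$ onto a neighborhood of infinity, such that $\Phi^*\Theta(e_1,e_3)=0$. The map $\Phi$ is $O(e^{-\epsilon t})$-close to the identity in $C^3$.
\end{prop}

\begin{proof}
Fix a large $t$. For a small function $u=u_1+iu_2$ on $N$, define
\[
\phi_u(x)=\big(\exp(u_1(x)e_2)(x),\ t+u_2(x)\big),
\]
where $\exp(se_2)$ is the flow of $e_2$. Since the Lie derivative of $e^3$ along $e_2$ is $-e^1$, we have
\[
\phi_u^*(e^2+i\,dt)=e^2+du,\qquad\phi_u^*\alpha=\alpha-ue^1 .
\]
The form $e^2$ vanishes on the leaves, and $\alpha$ and $e^1$ are closed on them. So on the leaves
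\[
\phi_u^*\Theta=d\big(u\alpha+P(u)\big),\qquad P(u)=-\tfrac12u^2e^1+\phi_u^*\eta .
\]
Put $P_j=P(u)(e_j)$ and $R(u)=e_1P_3-e_3P_1$. The equation to be solved is
\begin{equation}\label{eq:leaf}
\phi_u^*\Theta(e_1,e_3)=Lu+R(u)=0 .
\end{equation}

We also have $R(u)=u\,e_3u+(\phi_u^*d\eta)(e_1,e_3)$. Thus $P_1$, $P_3$ and $R$ are smooth functions of $x$, $t$, $u$, $e_1u$ and $e_3u$ alone. Let $\mathcal B$ be the Banach space with norm
\[
\|u\|=\|u\|_{H^5}+\|e_1u\|_{H^5}+\|e_3u\|_{H^5}.
\]
The space $H^5(N)$ is an algebra contained in $C^3(N)$. Hence $P_1,P_3,R$ are smooth maps from a small ball in $\mathcal B$ to $H^5(N)$, depending smoothly on $t$. Their norms are at most $C(\|u\|^2+e^{-\epsilon t})$. Their first derivatives in $u$ have norm at most $C(\|u\|+e^{-\epsilon t})$, and all derivatives involving $t$ are $O(e^{-\epsilon t})$.

Define $\mathcal S(u)=A_3P_1-A_1P_3$. By Lemma~\ref{lem:linear},
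\[
e_1\mathcal S(u)=-A_1R(u),\qquad e_3\mathcal S(u)=-A_3R(u),\qquad L\mathcal S(u)=-R(u).
\]
The first two identities show that $\mathcal S$ takes values in $\mathcal B$, so no derivatives are lost. For large $t$, $\mathcal S$ is a contraction of a ball of radius $Ce^{-\epsilon t}$. Its fixed point $u_t$ solves \eqref{eq:leaf}, by the third identity.

By the implicit function theorem, $u_t$ is smooth in $t$. Differentiating $u_t=\mathcal S(u_t)$ shows that all its $t$-derivatives are $O(e^{-\epsilon t})$ in $\mathcal B$. Put $\Phi(x,t)=\phi_{u_t}(x)$. If we cut $u_t$ off to zero below a large value of $t$, we get a self-map of $N\times\R$ which is uniformly $C^1$-close to the identity. It is therefore a diffeomorphism, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fol}]
A surface on which $\Theta$ vanishes is special Lagrangian, so Proposition~\ref{prop:conj} proves $(i)$.

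If $\R E$ is rational, the leaves are compact $K$-holomorphic tori. They are therefore smooth fibers of the fibration in Theorem~\ref{thm:ALH}$(ii)$.

Suppose $\R E$ is irrational, and identify the end with the model using $\Phi$. Each leaf is a cylinder which is dense in some $N\times\{t\}$. The flows of $e_2$ and $\partial_t$ permute the leaves. By Cartan's formula, $\beta_1=\iota_{e_2}\Theta$ and $\beta_2=\iota_{\partial_t}\Theta$ therefore restrict to closed forms on each leaf. They have type $(1,0)$, so they are holomorphic there. They are uniformly close to $\alpha$ and $i\alpha$.

It follows that $\nu=\beta_2/\beta_1$ is a bounded holomorphic function on each leaf. A leaf is bi-Lipschitz to a complete flat cylinder, hence conformal to $\C^*$. So $\nu$ is constant on leaves, and by density it depends only on $t$. The form
\[
\xi=e^2+\nu(t)\,dt
\]
is then closed. For every tangent vector $v$, the restriction of $\iota_v\Theta$ to the leaf is $\xi(v)\beta_1$. Hence $\xi$ is complex linear, and so it is holomorphic. This proves $(ii)$. Note that $|\xi|$ is bounded in the Calabi-Yau metric.

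In $(iii)$ the line $\R E$ is irrational. Suppose the foliation extends. It is then defined by a holomorphic section $\sigma$ of $T^*X\otimes\mathcal L$ with isolated zeros, for some line bundle $\mathcal L$. Near infinity $\sigma=\xi\otimes s$. The section $s$ has isolated zeros, and hence has none.

Choose a metric on $\mathcal L$ with $|s|=1$ near infinity. Its Chern form $\rho$ is a compactly supported $(1,1)$-form, Poincar\'e dual to an element of $H$. This element is zero, because $\rho\wedge\Theta=0$ and $[\Theta]$ is injective. In particular $\int\rho\wedge\kappa=0$.

The equation $dd^cf\wedge\kappa=\rho\wedge\kappa$ therefore has a bounded solution. To see this, solve the Neumann problem on an exhaustion of $X$. The Poincar\'e inequality on a fixed domain containing $\operatorname{supp}\rho$ bounds the Dirichlet energies of the solutions. After subtracting constants, they are uniformly bounded on $\operatorname{supp}\rho$ by elliptic estimates, and everywhere by the maximum principle. A subsequence converges.

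So $\mathcal L$ has a metric with trace-free curvature in which $|\sigma|$ is bounded. Since $X$ is Ricci-flat, the Bochner formula gives $\Delta|\sigma|^2=2|\nabla\sigma|^2$. The volume growth of $X$ is $r^{4/3}$, so bounded subharmonic functions are constant, and $\sigma$ is parallel. Its kernel splits $X$ locally as a product of two Ricci-flat real surfaces. Hence $X$ is flat, which is a contradiction.
\end{proof}

\section{Moduli of Ricci-flat metrics}\label{sec:moduli}

We return to the setting of Section~\ref{sec:res}. We first prove uniqueness.

\begin{prop}\label{prop:unique}
Let $\kappa,\kappa'$ be cohomologous complete K\"ahler forms on $X$ with $2\kappa^2=2\kappa'^2=\Theta\wedge\overline\Theta$. Then $\kappa'=T_h^*\kappa$ for some entire function $h$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:ddc} we may assume $\kappa'=\kappa+dd^c\varphi$. Put $\hat\kappa=\kappa+\kappa'$, so that $dd^c\varphi\wedge\hat\kappa=0$. The current $\pi_*(\varphi\hat\kappa)$ is then a harmonic function on $\C$. After subtracting a multiple of its pull-back from $\varphi$, we have $\int_{F}\varphi\hat\kappa=0$ for every smooth fiber $F$.

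Let $F=F_z$ with $|z|$ large. Let $G$ be the Green's function of the flat metric of area one on $F$. It satisfies
\[
|G(x,x')|\le C\big(y+\log^+(1/d(x,x'))\big).
\]
By \eqref{eq:fiber}, Lemma~\ref{lem:grad} and Proposition~\ref{prop:res}, we have $y\le Ct$, and $\hat\kappa|_F$ has density at most $Ce^{2t}$ with respect to the flat area form. Its total mass is $2V$. Integrating separately over $d(x,x')<e^{-2t}$ and over the complement gives
\[
\sup_{x\in F}\int_F|G(x,\cdot)|\,\hat\kappa\le Ct .
\]
We deduce two estimates:
\begin{equation}\label{eq:two}
\sup_F|\varphi|\le Ct,\qquad\int_F\varphi^2\hat\kappa\le Ct\int_Fd\varphi\wedge d^c\varphi .
\end{equation}
The first follows from Green's formula, since $-\hat\kappa\le dd^c\varphi\le\hat\kappa$ and $\varphi$ vanishes somewhere on $F$. For the second, let $\psi(x)=\int_FG(x,\cdot)\varphi\hat\kappa$. Then $\int_F\varphi^2\hat\kappa=\int_F\langle d\varphi,d\psi\rangle$. Schur's test gives $\int_F|d\psi|^2\le Ct\int_F\varphi^2\hat\kappa$, and we apply the Cauchy-Schwarz inequality.

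Let $e(T)=\int_{\{t<T\}}d\varphi\wedge d^c\varphi\wedge\hat\kappa$. Multiply $dd^c\varphi\wedge\hat\kappa=0$ by $\chi(t)^2\varphi$, where $\chi$ decreases from $1$ to $0$ on $[T,2T]$, and integrate by parts. This gives
\[
e(T)\le CT^{-2}\int_{\{T<t<2T\}}\varphi^2\,dt\wedge d^ct\wedge\hat\kappa .
\]
The first estimate in \eqref{eq:two} gives $e(T)\le CT$. Lemma~\ref{lem:grad} gives $dt\wedge d^ct\le C\hat\kappa$, so the second estimate gives $e(T)\le CT^{-1}e(2T)$. For large $T$ we obtain
\[
e(T)\le4^{-m}e(2^mT)\le C2^{-m}T\qquad\text{for all }m .
\]
Hence $\varphi$ is constant.
\end{proof}

\begin{cor}\label{cor:res}
Every SYZ surface falls under case $(i)$ of Proposition~\ref{prop:res}.
\end{cor}

\begin{proof}
In case $(ii)$ there is a flat product metric with the same cohomology class and volume form as $\kappa$. So $\kappa$ is flat.
\end{proof}

We turn to existence on $X=Y\setminus D$. Let $X_R=\{|z|>R\}$ with $R$ large. By a \emph{semi-flat metric} we mean a K\"ahler form $\kappa_{sf}$ on $X_R$, with $2\kappa_{sf}^2=\Theta\wedge\overline\Theta$, obtained from the standard semi-flat metric of \cite{GW2,Hein} by translation along a holomorphic section. The section may be multivalued, provided its branches differ by real linear combinations of periods.

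Every class in $H^2(X_R,\R)$ which is positive on the fiber contains a semi-flat metric. If $D$ is of additive type, this holds because $H^2(X_R,\R)=\R$. If $D$ is of type $I_k$ with $k\ge1$, it is \cite[Corollary 2.15]{CJL2}. If $D$ is smooth, write the fibers as $\C/(\Z+\tau(z)\Z)$ and translate by $(c_1+c_2\tau(z))\log z/2\pi i$ with $c_1,c_2\in\R$. The resulting metrics are asymptotically cylindrical.

We use the following form of the Tian-Yau existence theorem.

\begin{thm}[Tian-Yau \cite{TY}, Hein \cite{Hein}]\label{thm:Hein}
Let $\kappa_1$ be a K\"ahler form on $Y\setminus D$ which is semi-flat near $D$ and satisfies $\int(2\kappa_1^2-\Theta\wedge\overline\Theta)=0$. Then there is a complete K\"ahler form $\kappa=\kappa_1+dd^c\varphi$ with $2\kappa^2=\Theta\wedge\overline\Theta$. If $D$ is of type $I_k$ with $k\geq1$, the metric is $ALH^*$.
\end{thm}

For multivalued sections, see \cite[Theorem 2.16 and Appendix B]{CJL2} when $k\ge1$, and \cite[Theorem 4.1]{HHN} when $D$ is smooth.

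The next result describes the K\"ahler cone, which is asked for in \cite[Remark 2.21]{CJL2}; compare \cite{LL}.

\begin{prop}\label{prop:exist}
A class $b\in H^2(Y\setminus D,\R)$ is K\"ahler if and only if it is positive. In that case, for every non-zero rational $2$-form $\Theta$ with divisor $-D$, it contains a complete K\"ahler form $\kappa$ with $2\kappa^2=\Theta\wedge\overline\Theta$.
\end{prop}

\begin{proof}
K\"ahler classes are clearly positive. Let $b$ be positive. The only linear relations among fiber components in $H_2(Y,\R)$ come from the equality of the full fibers. So there is a class on $Y$ which agrees with $b$ on $Q$ and is positive on the components of $D$. It is relatively ample, and becomes K\"ahler after adding a large multiple of the fiber. Let $b_0$ be its restriction to $X$.

Let $\Lambda=\{n\in\Hom(H,\Z):n|_Q=0\}$. For $n\in\Lambda$, write $\tau_n=w\circ T_*$ using Lemma~\ref{lem:trans}. Both $\tau_n$ and $T_*$ preserve positivity, so $w=1$ by \eqref{eq:alcove}. Thus $b_0\circ\tau_n=b_0+b_0(E)n$ is K\"ahler. By convexity, so is every class in $b_0+\Lambda\otimes\R$. This set contains $b$.

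Let $\kappa_0$ be a K\"ahler form in $b$. We glue as in \cite{Hein,CC}. By Lemma~\ref{lem:ddc}, there is a semi-flat metric $\kappa_{sf}=\kappa_0+dd^c\varphi$ on $X_R$. Let $\chi(|z|)$ vanish near $\{|z|\le R\}$ and equal $1$ near infinity. Then $\kappa_0+dd^c(\chi\varphi)$ is positive along the fibers. Hence
\[
\kappa_1=\kappa_0+dd^c(\chi\varphi)+\pi^*\beta
\]
is K\"ahler for a suitable compactly supported $2$-form $\beta\ge0$ on $\C$. It lies in $b$.

The integral $\int(2\kappa_1^2-\Theta\wedge\overline\Theta)$ equals a constant plus $4b(E)\int\beta$. We can increase $\int\beta$ at will. We can also decrease it at will, by subtracting at most half of the horizontal part of $\kappa_{sf}$ over a large annulus. This is possible because the horizontal part is pulled back from a form of infinite area. So we can make the integral vanish, and Theorem~\ref{thm:Hein} applies.
\end{proof}

These metrics are not flat, since $Y\setminus D$ contains a singular fiber and hence a rational curve.

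\section{Mirror symmetry and applications}\label{sec:MS}

\subsection{The mirror involution}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Psi$ satisfies \eqref{eq:Psi} and takes fibers to fibers, then integrating over loops in the fibers shows that the fibrations are $T$-dual.

Conversely, suppose they are $T$-dual. By \eqref{eq:rot},
\[
Vc(\gamma)+ia(\gamma)=\Big(\int_\gamma\vartheta\Big)dz .
\]
Let $\gamma_1,\gamma_2$ be a basis of $H_1(F,\Z)$. The wedge product of the two corresponding forms vanishes, and its real part gives
\[
V^2\,c(\gamma_1)\wedge c(\gamma_2)=a(\gamma_1)\wedge a(\gamma_2)\ne0 .
\]
The same identity on $\check X$ reads $\check V^2a(\gamma_1)\wedge a(\gamma_2)=c(\gamma_1)\wedge c(\gamma_2)$. Hence $V\check V=1$, and
\[
\phi^*\big(\check V\check c(j\gamma)+i\check a(j\gamma)\big)=\frac iV\,\overline{\big(Vc(\gamma)+ia(\gamma)\big)} .
\]
So $\phi$ is anti-holomorphic off a finite set, and therefore everywhere.

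Identify the bases by $\phi$. Then $(X,-K,i\overline\Theta/V)$ and $(\check X,\check K,\check\Theta)$ are relatively minimal elliptic fibrations with sections and with the same period lattices. They have the same Weierstrass model. So there is an isomorphism $\Psi$ between them with
\begin{equation}\label{eq:conj}
\Psi^*\check\Theta=i\overline\Theta/V .
\end{equation}
The real and imaginary parts of \eqref{eq:conj} are \eqref{eq:Psi}. This proves $(i)$.

Next we describe all possible mirrors. Identify a mirror with $X$ by $\Psi$. By \eqref{eq:conj} we have $\check K=-K$ and $\check E=-E$. So $\kappa'=-\Re\check\Omega$ is a complete K\"ahler form on $(X,K)$, and
\begin{equation}\label{eq:mirror}
2\kappa'^2=V^{-2}\,\Theta\wedge\overline\Theta,\qquad\check\omega=\Im\Omega/V,\qquad\check\Omega=-\kappa'+i\omega/V .
\end{equation}
Put $b=V[\kappa']$. It is a positive class with $b(E)=1$. The classes $[\omega]$ and $[\Im\Omega]$ vanish on $Q$, so they are $W$-invariant. The exchange of period points is therefore equivalent to
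\begin{equation}\label{eq:swap}
b\circ w\equiv-B,\qquad\check B\circ w\equiv[\kappa]/V\pmod\Z .
\end{equation}

Conversely, let $b$ be a positive class with $b(E)=1$, and let $w\in W$ satisfy the first congruence. Proposition~\ref{prop:exist} gives a complete K\"ahler form $\kappa'$ in $b/V$ solving the first equation of \eqref{eq:mirror}. The other two equations define a Calabi-Yau structure on $X$, whose rotation is $(-K,-\kappa',i\overline\Theta/V)$. The map $\pi$ is a special Lagrangian fibration for it, with fibers of volume $1/V$. The second congruence defines a $B$-field, since $\kappa(E)=V$. The result is a mirror of $X$.

We now prove $(ii)$. If $\delta$ is a root, so is $\delta-mE$ for every $m\in\Z$. Hence
\begin{equation}\label{eq:nonint}
\text{a positive class $b$ with $b(E)=1$ takes no integer value on a root.}
\end{equation}
By \eqref{eq:swap}, if a mirror exists then both $B$ and $\check B$ are regular.

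Suppose $B$ is regular. Lift $-B$ to a homomorphism $H/\Z E\to\R$ and add the class of a section. This gives a real class $b_0\equiv-B$ with $b_0(E)=1$, which vanishes on no root. By \eqref{eq:alcove}, $b_0=b\circ w$ for some positive $b$ and some $w\in W$. So a mirror exists.

For $(iii)$, consider two mirrors with data $(\kappa'_l,b_l,w_l,\check B_l)$, $l=1,2$. The class $n=b_2\circ w_2-b_1\circ w_1$ is integral and vanishes on $E$. Thus $b_2\circ w_2=b_1\circ w_1\circ\tau_n$. By Lemma~\ref{lem:trans},
\[
w_1\circ\tau_n\circ w_2^{-1}=T_*\circ w
\]
for a translation $T$ and some $w\in W$. The classes $b_1\circ T_*$ and $b_2=b_1\circ T_*\circ w$ are both positive, so $w=1$ by \eqref{eq:alcove}.

Hence $T^*\kappa'_1$ and $\kappa'_2$ are cohomologous. By Proposition~\ref{prop:unique} they are equal, after composing $T$ with some $T_h$. This does not change $T_*$. The map $T$ preserves $\Theta$, and
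\[
\check B_1\circ T_*\equiv([\kappa]/V)\circ\tau_n\circ w_2^{-1}=([\kappa]/V+n)\circ w_2^{-1}\equiv\check B_2 .
\]
So $T$ is an isomorphism between the two mirrors. Finally, Definition~\ref{def:mirror} is symmetric in $X$ and $\check X$, so the mirror of $\check X$ is $X$.
\end{proof}

\subsection{Del Pezzo surfaces and rational elliptic surfaces}

We recall the results that we need.

\begin{itemize}
\item[(a)] The Tian-Yau metric on the complement of a smooth anti-canonical curve in a del Pezzo surface is exact, $ALH^*$, and of Tian-Yau type \cite{TY,HSVZ1}. Conversely, a surface of Tian-Yau type is biholomorphic to the complement of such a curve in a weak del Pezzo surface, and $\Omega$ has a simple pole along the curve \cite[Theorems 1.2 and 1.4]{HSVZ2}.
\item[(b)] If a diffeomorphism between two $ALH^*$ surfaces identifies the classes $[\omega]$ and $[\Omega]$, then some diffeomorphism identifies the forms $\omega$ and $\Omega$ \cite[Section 3]{CJL3}.
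\item[(c)] Let $D$ be an $I_k$ fiber of a rational elliptic surface $Y$, and normalize the $2$-form to have period $1$ on a bad cycle. A class in $D^\perp$ restricts trivially to $D$ if and only if its lifts to $H$ have integer periods \cite[Proposition 3.12]{Fr}. Each deformation family contains a unique pair $(Y_e,D_e)$ for which all periods are integers \cite[Theorem 1.8]{GHK}, \cite[Theorem 3.17]{Fr}. We write $X_e=Y_e\setminus D_e$.
\item[(d)] There are ten families of such pairs and ten families of del Pezzo pairs. They are matched by $k$ and the first homology of the complement. The normalized periods of $\check\Omega$ are holomorphic local coordinates on the space of marked del Pezzo pairs. See \cite[Section 5.2]{CJL2}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:dP}]
The end of $Y\setminus D$ has first Betti number $2$ exactly when $D$ has type $I_k$ with $k\ge1$. Its first homology is then $\Z^2\oplus\Z/k$. Together with Proposition~\ref{prop:unique} and Theorem~\ref{thm:Hein}, this shows that being $ALH^*$ is a topological property of an SYZ surface. Mirror surfaces are diffeomorphic. So the involution preserves this property, as well as $k$ and the family.

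Let $X$ be an $ALH^*$ SYZ surface. We claim that
\begin{equation}\label{eq:types}
\begin{aligned}
X\text{ is of Tian-Yau type}&\iff|q|=1\text{ on }H_\infty,\\
X\text{ is elliptic}&\iff p\text{ has finite order on }H_\infty .
\end{aligned}
\end{equation}
The form $\omega$ is asymptotic to a unit linear combination of $\omega_1,\omega_2,\omega_3$. It vanishes on $H_\infty$ exactly when this combination is $\pm\omega_3$, and the sign can be changed by changing the coframe. This proves the first line.

If $X$ is elliptic, the class $\mathsf F\in H_\infty$ of a $J$-holomorphic fiber has $\Omega(\mathsf F)=0$. So $p=1$ on the subgroup generated by $E$ and $\mathsf F$, which has finite index. Conversely, if $p$ has finite order, then $[\Omega]/V$ is rational on $H_\infty$. It therefore vanishes on a primitive class $\mathsf F$. By Theorem~\ref{thm:ALH}$(ii)$, $\mathsf F$ is the fiber class of an elliptic fibration for some parallel complex structure. This structure is $\pm J$, because $\Omega(\mathsf F)=0$. Corollary~\ref{cor:res}, applied to this fibration, shows that $X$ is elliptic.

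This proves \eqref{eq:types}. Since the involution exchanges $p$ and $q$, part $(i)$ follows.

For $(ii)$, restrict to the given family and to $V=1$. The involution is a bijection from the surfaces with $q\equiv1$ and regular $B$-field onto those with $p\equiv1$ and regular $B$-field. We identify these two sets in turn.

\smallskip
\emph{Surfaces with $q\equiv1$.} This condition means that $\omega$ is exact and $B=0$. By (a) and Theorem~\ref{thm:ALH}$(ii)$, every triple $(\check Y,\check D,\gamma)$ gives such a surface, with the circle bundle over $\gamma$ as fiber class.

Conversely, such a surface is a weak del Pezzo complement, by \eqref{eq:types} and (a). It contains no compact $J$-holomorphic curve, since $\omega$ is exact. So the compactification is a del Pezzo surface. By (b), the Calabi-Yau structure is isomorphic to the Tian-Yau structure. The isomorphism preserves $E$, which is the only class in $H_\infty$ with $\Omega(E)=1$.

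The triple is determined by the SYZ surface. Indeed, the regular functions on the affine surface $\check Y\setminus\check D$ are the holomorphic functions $f$ with $\log|f|\le C(1+r^{4/3})$, where $r$ is the Tian-Yau distance. So a holomorphic isometry is an isomorphism of affine surfaces. The induced birational map and its inverse cannot contract the elliptic curves at infinity. Hence they are isomorphisms.

The zero $B$-field is regular exactly when the special Lagrangian fibers are irreducible. A component of a reducible fiber is a class $\delta$ with $\delta^2=-2$ and $\Im\Omega(\delta)=0$, so the triple lies on a wall.

Conversely, suppose $\delta\in H$ has these two properties. Then $\Theta(\delta)=0$. Write $(X,K)=Y\setminus D$. By (c), $\delta$ defines a line bundle on $Y$ which is trivial on $D$. If $h^0(\delta)=0$, the restriction sequence and Serre duality give $h^1(-\delta)=h^1(\delta-D)\ne0$ and $h^2(-\delta)=0$. Since $\chi(-\delta)=0$, we get $h^0(-\delta)\ne0$. So one of $\pm\delta$ is effective, and it is supported in fibers. Its part in $D$ is orthogonal to every component of $D$, and so has square zero. Hence some fiber in $X$ is reducible. The first set is therefore $\check{\mathcal M}^\circ_{cpx}$.

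\smallskip
\emph{Surfaces with $p\equiv1$.} Here $[\kappa]$ is integral. By \eqref{eq:nonint} there are no roots, so every $B$-field is regular. By \eqref{eq:types}, $X$ is elliptic. The group $H_\infty$ is generated by the $J$-holomorphic fiber $\mathsf F$ and a bad cycle. Since $[\Omega]$ is integral, $\Omega(\mathsf F)=0$ and $\Omega(E)=1$, the bad cycle has period $\pm1$.

By (c), $(X,J)$ is isomorphic to $X_e$, and $\Omega$ corresponds to $\pm\Omega_e$. After composing with fiberwise inversion, the sign is $+$. Then $E=\mathsf C+m\mathsf F$ for some $m\in\Z$. Apply Lemma~\ref{lem:trans} to the elliptic fibration of $X_e$, with $n=-m[\Omega_e]$. Reflections fix $H_\infty$, so we obtain a translation taking $E$ to $\mathsf C$. Thus $X$ determines a point $B+i[\omega]$ of $\mathcal M_{\text{K\"ah}}$.

Conversely, take a point of $\mathcal M_{\text{K\"ah}}$. By Propositions~\ref{prop:exist} and~\ref{prop:unique}, applied to $(X_e,\Omega_e)$, the class $[\omega]$ contains a Calabi-Yau metric. It is unique up to translations which act trivially on $H$. Since $\omega(\mathsf C)=\Im\Omega_e(\mathsf C)=0$, Theorem~\ref{thm:ALH}$(ii)$ gives a special Lagrangian fibration with fiber class $\mathsf C$. We obtain an SYZ surface with $V=1$ and $p\equiv1$, unique up to isomorphism. The second set is therefore $\mathcal M_{\text{K\"ah}}$.

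\smallskip
The resulting bijection satisfies $q=\check p\circ\mu$ by Definition~\ref{def:mirror}. This is the statement about local coordinates.
\end{proof}

\begin{rk}
Suppose $X$ is elliptic and its special Lagrangian fiber is an $m$-quasi-bad cycle $E=m\mathsf C+m'\mathsf F$ in the sense of \cite{CJL2}. Then $p(\mathsf C)=e^{2\pi i/m}$ and $p(\mathsf F)=1$. So the $B$-field of the mirror has order exactly $m$ on $H_\infty$. In this way the non-standard quasi-regular metrics of \cite{CJL2} are mirror to torsion $B$-fields at infinity.
\end{rk}

\begin{thebibliography}{99}

\bibitem{AKO} D. Auroux, L. Katzarkov, D. Orlov, \emph{Mirror symmetry for del Pezzo surfaces: vanishing cycles and coherent sheaves}, Invent. Math. 166 (2006).

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{CC} G. Chen, X. Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (III)}, Math. Ann. 380 (2021).

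\bibitem{CV} G. Chen, J. Viaclovsky, \emph{Gravitational instantons with quadratic volume growth}, arXiv:2110.06498.

\bibitem{CFSTZ} Y. Chen, S. Filip, S. Sun, V. Tosatti, J. Zhang, \emph{Compact K\"ahler surfaces with semipositive anticanonical bundle}, arXiv:2609.26716.

\bibitem{CW} Y. Chen, C. Wei, \emph{ALH gravitational instantons and rational surfaces}, arXiv:2609.26439.

\bibitem{CJL1} T. C. Collins, A. Jacob, Y.-S. Lin, \emph{Special Lagrangian submanifolds of log Calabi-Yau manifolds}, Duke Math. J. 170 (2021).

\bibitem{CJL2} T. C. Collins, A. Jacob, Y.-S. Lin, \emph{The SYZ mirror symmetry conjecture for del Pezzo surfaces and rational elliptic surfaces}, arXiv:2012.05416.

\bibitem{CJL3} T. C. Collins, A. Jacob, Y.-S. Lin, \emph{The Torelli theorem for $ALH^*$ gravitational instantons}, arXiv:2111.09260.

\bibitem{Fr} R. Friedman, \emph{On the geometry of anticanonical pairs}, arXiv:1502.02560.

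\bibitem{GHK} M. Gross, P. Hacking, S. Keel, \emph{Moduli of surfaces with an anti-canonical cycle}, Compos. Math. 151 (2015).

\bibitem{GW1} M. Gross, P. M. H. Wilson, \emph{Mirror symmetry via 3-tori for a class of Calabi-Yau threefolds}, Math. Ann. 309 (1997).

\bibitem{GW2} M. Gross, P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000).

\bibitem{HHN} M. Haskins, H.-J. Hein, J. Nordstr\"om, \emph{Asymptotically cylindrical Calabi-Yau manifolds}, J. Differential Geom. 101 (2015).

\bibitem{Hein} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. 25 (2012).

\bibitem{HSVZ1} H.-J. Hein, S. Sun, J. Viaclovsky, R. Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. 35 (2022).

\bibitem{HSVZ2} H.-J. Hein, S. Sun, J. Viaclovsky, R. Zhang, \emph{Asymptotically Calabi metrics and weak Fano manifolds}, arXiv:2111.09287.

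\bibitem{Hit} N. Hitchin, \emph{The moduli space of special Lagrangian submanifolds}, Ann. Scuola Norm. Sup. Pisa 25 (1997).

\bibitem{Ko} T. Koike, \emph{Ueda theory for compact curves with nodes}, arXiv:1507.00109.

\bibitem{LLL} S.-C. Lau, T.-J. Lee, Y.-S. Lin, \emph{SYZ mirror symmetry for del Pezzo surfaces and affine structures}, arXiv:2206.01681.

\bibitem{LL} T.-J. Lee, Y.-S. Lin, \emph{Period domains for gravitational instantons}, arXiv:2208.13083.

\bibitem{Li} P. Li, \emph{Geometric analysis}, Cambridge Univ. Press, 2012.

\bibitem{LT} Y.-S. Lin, R. Takahashi, \emph{Collapsing of $ALH^*$-gravitational instantons}, arXiv:2305.16096.

\bibitem{Oz} T. Ozuch, \emph{Energy and topology of Ricci-flat 4-manifolds}, arXiv:2611.33132.

\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-type inequalities}, Cambridge Univ. Press, 2002.

\bibitem{SYZ} A. Strominger, S.-T. Yau, E. Zaslow, \emph{Mirror symmetry is $T$-duality}, Nuclear Phys. B 479 (1996).

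\bibitem{SZ} S. Sun, R. Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. 232 (2024).

\bibitem{TY} G. Tian, S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. 3 (1990).

\bibitem{Va} U. Varolgunes, \emph{Homological mirror symmetry for affine log Calabi-Yau surfaces}, arXiv:2608.13779.

\end{thebibliography}

\end{document}
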